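\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
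\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\wM}{\widetilde{M}}
\newcommand{\wS}{\widetilde{S}}

\title[Anosov flows and invariant connections]{Anosov flows and invariant
connections: The smooth splitting case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension, the structure of the transitive Anosov flows
that have smooth stable and unstable bundles and preserve an affine connection.
Up to a finite covering and a special time change, such a flow is the suspension
of a nilmanifold automorphism, the geodesic flow of a locally symmetric space of
rank one, or an affine torus extension of a real hyperbolic geodesic flow. For
flows preserving a pseudo-Riemannian metric we obtain an exact characterization.
We also show that the third family contains flows with analytic splitting that
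are not orbit equivalent to any algebraic flow.
\end{abstract}

\maketitle

\section{Introduction}
\label{section-intro}
Throughout, $M$ is a closed connected manifold and $\phi^t$ is an Anosov flow on
$M$, with generator $X$ and splitting $TM=E^-\oplus\R X\oplus E^+$ into stable,
orbit and unstable directions. Smooth means $C^\infty$, and all flows,
connections and metrics are smooth. The flow is called \emph{algebraic} if
$M=\Gamma_1\backslash G_1/K_1$, where $G_1$ is a Lie group, $\Gamma_1$ is
discrete and $K_1$ is compact, and $\phi^t$ is given by a one-parameter subgroup
that centralizes $K_1$. These flows were studied by Tomter \cite{Tomter}. They
have analytic splitting and they preserve a connection and a volume.

For a general Anosov flow the bundles $E^\pm$ are only H\"older continuous, and
their smoothness is known to be very restrictive. Ghys \cite{Ghys} proved that
in dimension $3$ it makes the flow algebraic, up to finite coverings and a
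\emph{special time change}. By the latter we mean the replacement of a generator
$X_0$ with
$$
 \frac{X_0}{c+\alpha(X_0)},
$$
where $c>0$, $\alpha$ is a closed $1$-form and the denominator is positive.
Following work of Kanai \cite{Kanai}, Benoist, Foulon and Labourie \cite{BFL}
reached the same conclusion for contact flows of any dimension. Benoist and
Labourie \cite{BL} proved the analogous theorem for transitive Anosov
diffeomorphisms that preserve a connection. Fang \cite{Fang} treated the flows
of dimension $5$ that preserve a pseudo-Riemannian metric.

These theorems leave the problem of describing the flows with smooth splitting
that preserve a connection, or a metric, but are neither contact flows nor
suspensions. They also suggest that all such flows should be algebraic. To our
knowledge both matters have remained open. In this work we obtain the
description, and we show that algebraicity fails.

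We first introduce the models. Let $\s$ be a simple Lie algebra of real rank
one, with symmetric space $\HH$ and simply connected group $\wS$. Choose a
hyperbolic element $L_0\in\s$ for which the least positive eigenvalue of
$\ad L_0$ is $1$. The signs of the eigenvalues give
$\s=\s^-\oplus\s^0\oplus\s^+$, where $\s^0=\R L_0\oplus\fm$ with $\fm$ compact.
If $S_\fm\subset\wS$ is the connected subgroup with Lie algebra $\fm$, then
$Y=\wS/S_\fm$ is the universal covering of the unit tangent bundle of $\HH$. Its
geodesic flow is $g^t(sS_\fm)=s\exp(-tL_0)S_\fm$, with stable and unstable
bundles $E_Y^\pm$. We denote by $S$ the quotient of $\wS$ that acts effectively
on $Y$. There are three types of models.

\emph{Type I.} The suspension of an Anosov automorphism of a nilmanifold.

\emph{Type II.} The flow $g^t$ on $\Lambda\backslash Y$, where $\Lambda\subset S$
is a cocompact lattice acting freely.

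\emph{Type III.} The flow $g^t\times\mathrm{id}$ on
$\Gamma\backslash(Y\times V)$, where $\s=\so(1,n)$ with $n\geq2$, and the
following data are given.
\begin{enumerate}
\item A cocompact lattice $\Lambda\subset\wS$ acting freely on $Y$.

\item A representation $\rho_1$ of $\wS$ on a real vector space $V\neq0$ which is
\emph{spinorial}: the eigenvalues of $L_0$ lie in $\frac12+\Z$. We let $V^\pm$ be
the sums of the positive and of the negative eigenspaces, and we write
$V^\pm(y)=\rho_1(s)V^\pm$ for $y=sS_\fm$.

\item A representation $\rho_2:\Lambda\to\GL(V)$ that commutes with $\rho_1(\wS)$
and is \emph{slow}: for a compact set $D$ with $\Lambda D=Y$, there are $C>0$ and
$\theta<\frac12$ such that $\|\rho_2(\gamma)\|\leq Ce^{\theta|t|}$ whenever
$g^tD$ meets $\gamma D$.

\item A lattice $\Delta\subset V$ preserved by $\rho=\rho_1\rho_2$.

\item A group $\Gamma$ of diffeomorphisms of the form
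\begin{equation}\label{eq-III}
 (y,v)\mapsto(\gamma y,\rho(\gamma)v+\sigma(y)),\qquad\gamma\in\Lambda,
\end{equation}
which commute with the flow and preserve both distributions
$E_Y^\pm\oplus V^\pm(y)$. The map $\Gamma\to\Lambda$ is required to be onto, with
kernel the translations by $\Delta$.
\end{enumerate}
We call a model of type III \emph{flat} if all the maps $\sigma$ are constant.

\begin{theorem}\label{thm-main}
Suppose that $\phi^t$ is transitive, that $E^\pm$ are smooth and that $\phi^t$
preserves an affine connection. Then, on a finite covering of $M$, the flow is
smoothly conjugate to a special time change of a model of type I, II or III.

Conversely, every model is an Anosov flow with smooth splitting. The models of
types I and II and the flat models of type III preserve a connection. These
properties persist under special time changes.
\end{theorem}

We do not determine which non-flat models of type III preserve a connection.
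This issue disappears for metrics, where we obtain the following
characterization. No transitivity assumption is needed, since an invariant
metric provides an invariant volume.

\begin{theorem}\label{thm-metric}
If $E^\pm$ are smooth, then the following conditions are equivalent:
\begin{enumerate}
\item The lift of $\phi^t$ to some finite covering preserves a pseudo-Riemannian
metric.

\item The lift of $\phi^t$ to some finite covering is smoothly conjugate to a
special time change of one of the following:
\begin{itemize}
\item a model of type I whose automorphism preserves a nondegenerate quadratic
form on the nilpotent Lie algebra,
\item a model of type II,
\item a flat model of type III for which $V$ has a nondegenerate quadratic form
invariant under $\s^0$ and $\rho_2(\Lambda)$.
\end{itemize}
\end{enumerate}
\end{theorem}

It follows that in even dimensions only suspensions occur, and that type III
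does not occur below dimension $7$ (Corollary~\ref{cor-dimension}). In
particular, we recover the theorem of \cite{Fang}.

Tomter's algebraic flows on torus bundles are of type III. The representation
$\rho_2$ leaves room for others, and the next result shows that they exist.

\begin{theorem}\label{thm-example}
There is an analytic Anosov flow on a closed manifold $M$ of dimension $19$ that
has analytic splitting and preserves an analytic pseudo-Riemannian metric, and
such that no finite covering of $M$ has the fundamental group of a manifold
carrying an algebraic Anosov flow. In particular, no finite covering of this flow
is orbit equivalent to an algebraic flow.
\end{theorem}

Anosov flows on torus bundles over geodesic flows have been considered before,
see for example \cite{BBGR}. The point of Theorem~\ref{thm-example} is the
smoothness of the splitting. Our arguments say nothing about flows without an
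invariant connection, but they suggest the following replacement for
algebraicity.

\begin{conjecture}
Up to a finite covering, every transitive Anosov flow with smooth splitting is
orbit equivalent to a model of type I, II or III.
\end{conjecture}

Our approach has a parallel in the study of isometric actions of simple Lie groups in
\cite{Quiroga}, which builds on Gromov \cite{Gromov}. There, Killing fields that
vanish at a point turn the normal space to an orbit into a module. The $2$-form
that obstructs the integrability of the normal bundle is a homomorphism of
modules, and representation theory then yields either a splitting or a simple Lie
algebra. For a flow, the normal bundle is $E^-\oplus E^+$ and the obstruction is
$d\lambda$, where $\lambda$ is the $1$-form with $\lambda(X)=1$ and kernel
$E^-\oplus E^+$. Closed orbits supply the Killing fields. The three types turn
out to correspond to $d\lambda$ being zero, nondegenerate, or neither.

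In Section~\ref{section-Killing} we construct the Killing fields and prove
completeness, adapting the method of \cite{BFL} and \cite{BL}. In
Section~\ref{section-module} we show that at most one simple factor, of rank one,
acts transversely to the orbits. The use of closed orbits for this purpose is
also in the spirit of \cite{BFL}. Section~\ref{section-models} treats the models.
Theorems~\ref{thm-main} and \ref{thm-metric} are proved in
Section~\ref{section-proof}. Theorem~\ref{thm-example} is obtained in
Section~\ref{section-example} from a modular embedding of Cohen and Wolfart
\cite{CW}.

\section{Killing fields of Anosov flows with an invariant connection}
\label{section-Killing}
In this section and the next one we assume the hypotheses of
Theorem~\ref{thm-main}. We refer to \cite{FH} for the basic facts on Anosov flows.
In particular, closed orbits are dense, and transitivity passes to finite
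coverings. By the local product structure, a nonempty subset of $M$, or of its
universal covering $\wM$, that is saturated by orbits and by stable and unstable
leaves is the whole manifold.

Project the given connection onto each of the summands $E^\pm$, and declare $X$
to be parallel. This yields an invariant connection $\nabla$ for which $X$ and
$E^\pm$ are parallel. Let $F$ be the bundle of frames that contain $X$ and are
adapted to the splitting. We also write $E^\pm$ for the corresponding subspaces of
$\R^d$, $d=\dim M$, so that the structure group is $H=\GL(E^-)\times\GL(E^+)$. The
solder and connection forms define a flow invariant parallelism $\omega$ on $F$,
with values in $\R^d\oplus\h$. A vector field on which $\omega$ is constant will
be called \emph{constant}.

Let $\kappa^k$ be the $H$-equivariant function on $F$ that records the torsion,
the curvature and their covariant derivatives up to order $k$. If an invariant
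metric is given, we include it and its derivatives as well. The first lemma is the
usual argument of Singer and Gromov.

\begin{lemma}\label{lemma-open}
There are an open dense invariant set $M_0\subset M$, an algebraic subgroup
$B\subset H$, an invariant $B$-reduction $P$ of $F|_{M_0}$ and a subspace
$\z\subset\R^d\oplus\h$ with the following properties.
\begin{enumerate}
\item $P$ is a level set of some $\kappa^k$, and $\omega(T_pP)=\z$ for all
$p\in P$. The constant fields on $P$ form a Lie algebra, identified with $\z$, on
which $B$ acts by automorphisms.

\item The lift of $X$ is a central element $X\in\z$.

\item There is a hyperbolic element $L\in\fb$ with positive eigenvalues on $E^+$
and negative eigenvalues on $E^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p_0$ be a frame over a point with dense orbit, and let $w_k=\kappa^k(p_0)$.
The image of $\kappa^k$ lies in the closure of the orbit $Hw_k$, which is locally
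closed. Hence $\kappa^k$ takes values in $Hw_k$ over an open dense set. The
stabilizers of the $w_k$ form a decreasing sequence of algebraic groups, so that
$w_k$ and $w_{k+1}$ have the same stabilizer $B$ for some $k$. Let
$P=\{\kappa^{k+1}=w_{k+1}\}$ and let $M_0$ be its projection. Over $M_0$ we also
have $P=\{\kappa^k=w_k\}$, and so $TP=\ker d\kappa^k$. Since
$d\kappa^k\circ\omega^{-1}$ is determined by $\kappa^{k+1}$, the space
$\omega(T_pP)$ does not depend on $p$. The brackets of constant fields are
determined by $\kappa^0$, which proves (1).

The value of $\omega$ on the lift of $X$ is determined by the torsion, so this lift
is constant on $P$. It preserves $\omega$, and (2) follows.

For $p\in P$ over a point of period $T$ we have $\phi^T(p)=pb$ with $b\in B$. The
hyperbolic part of $b$ is $\exp L$ for some $L\in\fb$, and this $L$ satisfies (3).
\end{proof}

The signs of the eigenvalues of $\ad L$ give $\z=\z^-\oplus\z^0\oplus\z^+$. The
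subalgebras $\z^\pm$ project onto $E^\pm$, and $\z^0\subset\R X+\fb$.

\begin{lemma}\label{lemma-complete}
The constant fields on $P$ are complete, and $M_0=M$.
\end{lemma}
\begin{proof}
Let $(\xi,A)\in\z^-$. Then $\xi\in E^-$ and $A$ is nilpotent. An integral curve in
$F$ of this constant field has the form $p(t)=u(t)e^{tA}$, where $u(t)$ is a
parallel frame along a curve $c$ with $\dot c(t)=u(t)e^{tA}\xi$. Such a curve
exists on any bounded interval. Indeed, $\phi^s$ preserves $\nabla$, and for large
$s$ it makes the prescribed velocities as small as we wish.

If $\Theta$ is an invariant tensor, then $\nabla^j\Theta(v_1,\dots,v_j)=0$ for
$v_1,\dots,v_j\in E^-$ and $j$ large. This follows by applying $\phi^s$, which
contracts the $v_i$ exponentially and distorts the remaining arguments at a rate
independent of $j$. Since $e^{tA}\xi$ is a polynomial with values in $E^-$, the
components of $\Theta$ in the frame $u(t)$ are polynomials in $t$. Thus
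$\kappa^k(p(t))$ is a polynomial for every $k$. If $p(0)\in P$, then $p(t)\in P$
for small $t$, and hence for all $t$.

So the fields in $\z^-$ are complete on $P$. The same holds for $\z^+$, $\fb$ and
$X$. By Palais' theorem \cite{Palais}, a finite dimensional Lie algebra generated
by complete vector fields integrates to an action. We obtain a right action on $P$
of the simply connected group $\widetilde Z$ with Lie algebra $\z$.

Let $Z^-$ and $B^-$ be the simply connected groups with Lie algebras $\z^-$ and
$\z^-\cap\fb$. For $p\in P$ over $x$, the orbit map induces a local diffeomorphism
from $Z^-/B^-$ to the stable leaf of $x$, with image in $M_0$. The leaf is totally
geodesic. The pullback of its connection is left invariant and independent of $p$,
so it is also invariant under the contractions $e^{sL}$, $s>0$. Hence it is
geodesically complete. Every point of the leaf is joined to $x$ by a geodesic of
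the leaf, as one sees by applying $\phi^s$ with $s$ large. Therefore the leaf lies
in $M_0$. The same holds for unstable leaves, and so $M_0=M$.
\end{proof}

Let $\Gamma=\pi_1(M)$ and let $\OO$ be the space of orbits of the lifted flow on
$\wM$. The bundles $E^\pm$ and the form $d\lambda$ descend to $\OO$. So does the
restriction to $E^-\oplus E^+$ of an invariant metric. This restriction is
nondegenerate, because invariance makes $X$ orthogonal to $E^\pm$.

\begin{proposition}\label{prop-G}
The space $\OO$ is a simply connected manifold. After passing to a finite covering
of $M$, there is a connected Lie group $G\supset\Gamma$ acting effectively and
transitively on $\OO$, together with a representation $\Ad:G\to\GL(\z)$, such that:
\begin{enumerate}
\item $G$ preserves $E^\pm$, $d\lambda$ and the metric, if one is given.

\item $\Ad$ has discrete kernel, its image is the identity component of a real
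algebraic group, and $\Ad(\Gamma)$ is Zariski dense in that image.

\item For $o\in\OO$, the stabilizer $G_o$ is connected, and $\Ad$ maps it
isomorphically onto the identity component of a real algebraic group.
\end{enumerate}
\end{proposition}
\begin{proof}
The orbit map $\widetilde Z\to P\to M$ identifies $\wM$ with
$\widetilde Z/\widetilde B$, where $\widetilde B$ is the connected subgroup with Lie
algebra $\fb$. Let $Z$ be the group of diffeomorphisms of $\wM$ that preserve
$\nabla$, $X$, $E^\pm$ and the metric. It contains the left translations and the
automorphisms induced by $B$. Hence $Z$ is transitive, with stabilizer $B$ and Lie
algebra $\z$. It contains $\Gamma$, and the flow is central in it.

The group $B$ acts faithfully on $\z/\fb$. A central element of $\z$ lies in
$\z^0\subset\R X+\fb$, so the center is $\R X$. The Lie algebra $\ad(\z)$ is
algebraic, because it is spanned by the algebraic subalgebras $\ad(\fb)$ and
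$\ad(\z^\pm)$. The group $B\exp(\R X)$ is open in $\Ad^{-1}(\Ad B)$, hence closed in
$Z$. Thus $\OO=Z/B\exp(\R X)$ is a manifold. It is simply connected, since
$\wM\to\OO$ is a fibration with connected fibers. The group
$\overline Z=Z/\exp(\R X)$ acts effectively on $\OO$ with stabilizer $B$, and
$\Gamma$ embeds in it because the flow is not periodic.

Let $G_1\subset\overline Z$ be the preimage of the Zariski closure of $\Ad(\Gamma)$,
and let $\g$ be its Lie algebra. The orbits of $G_1$ are locally closed, and
$\Gamma$ has a dense orbit in $\OO$. So $G_1$ has an open orbit. It contains a point
$o$ corresponding to a closed orbit of the flow, which is fixed by some
$\gamma\in\Gamma$ that contracts its stable leaf. The Lie algebra $\g$ surjects onto
$T_o\OO$, so the subalgebra of $\g$ contracted by $\Ad(\gamma)$ surjects onto $E^-$.
The orbit of $o$ under the corresponding subgroup is open in the stable leaf and
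invariant under $\gamma$. Hence it is the whole leaf. By homogeneity, the open orbit
of $G_1$ is saturated by stable leaves, and likewise by unstable leaves. Therefore
$G_1$ is transitive.

Its stabilizer $G_1\cap B$ is algebraic, so $G_1$ has finitely many components. Let
$G$ be the identity component, and replace $\Gamma$ with $\Gamma\cap G$. The group
$G_o$ is connected because $\OO$ is simply connected.
\end{proof}

From now on, algebraic notions in $G$ refer to the representation $\Ad$. Recall from
\cite[\S12]{Borel} that the \emph{regular} elements form a nonempty Zariski open
set. The centralizer in $\g$ of the semisimple part of a regular element $\gamma$ is
a Cartan subalgebra, and $\gamma$ centralizes the maximal torus of that subalgebra.

\section{The module structure transverse to the orbits}
\label{section-module}
For $o\in\OO$, the normal space $T_o\OO=\g/\g_o=E^-\oplus E^+$ is a $\g_o$-module
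in which $E^\pm$ are submodules. Suppose that $\gamma\in\Gamma\setminus\{1\}$ fixes
$o$. Then $\gamma$ translates the corresponding orbit by some time $T\neq0$, this
orbit is closed in $M$, and $\gamma^{-1}$ acts on $T_o\OO$ as $D\phi^T$. We need a
large supply of such elements. The next lemma is a variant of a result of Adachi
\cite{Adachi}.

\begin{lemma}\label{lemma-semigroup}
There is a semigroup $\Sigma$ that generates $\Gamma$ as a group and whose elements
each translate some orbit by a positive time. In particular, $\Sigma$ is Zariski
dense in $G$.
\end{lemma}
\begin{proof}
Let $D\subset\wM$ be a small open ball centered over a nonperiodic point. Let
$\Sigma$ be the semigroup generated by the $\gamma$ for which $\phi^tD$ meets
$\gamma D$ for some $t\geq1$. An element of $\Sigma$ is represented by a closed
pseudo-orbit with small jumps. By shadowing, it is represented by a closed orbit.

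Let $\Gamma'$ be the group generated by $\Sigma$, and let $\Omega=\Gamma'\phi^\R D$.
If $\phi^tD$ meets $\gamma D$ with $|t|<1$, then $\gamma=1$. Hence $\gamma\Omega$
meets $\Omega$ only for $\gamma\in\Gamma'$. If $x\in\Omega$ projects to a point with
dense forward orbit, then $\phi^tx$ passes close to the center of a translate of
$D$ at arbitrarily large times. These translates lie in $\Omega$, so $\Omega$
contains the stable leaf of $x$. Such points are dense, and so $\overline\Omega$ is
saturated by stable leaves. The same holds for unstable leaves. Thus $\Omega$ is
dense and $\Gamma'=\Gamma$. Finally, the Zariski closure of a semigroup is a group.
\end{proof}

Let $\fu$ be the unipotent radical of $\g$ and $U\subset G$ the corresponding
subgroup.

\begin{proposition}\label{prop-dichotomy}
There are a point $o\in\OO$, a Levi decomposition $\g=\fr\ltimes\fu$ and a
hyperbolic element $L_0\in\fr\cap\g_o$, with positive eigenvalues on $E^+$ and
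negative eigenvalues on $E^-$, such that one of the following holds.
\begin{enumerate}
\item[(a)] $\fr\subset\g_o$ and $L_0$ is central in $\fr$.

\item[(b)] $\fr=\s\oplus\fr'$, where $\s$ is a simple ideal of real rank one that
contains $L_0$, and $\fr'\subset\g_o$. The projection of $\g_o$ to $\s$ is $\s^0$.
Moreover, some element of $\Gamma$ translates one orbit forward and another one
backward.
\end{enumerate}
\end{proposition}
\begin{proof}
Call an element loxodromic if the hyperbolic part of its image in the semisimple
quotient of $G$ lies in an open Weyl chamber. By the theorem of Abels, Margulis and
Soifer \cite{AMS}, there is a finite subset of $\Sigma$ such that every element of
$\Sigma$ becomes loxodromic after multiplication by one of its members. So the
loxodromic elements of $\Sigma$ are Zariski dense in $G$, and we can choose one,
$\gamma$, that is regular. Let $o$ be an orbit that $\gamma$ translates forward.

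The Cartan subalgebra determined by $\gamma$ contains a maximal $\R$-split torus
$\fa$ of $\g$, and the hyperbolic part of $\gamma^{-1}$ is $\exp L$ with $L\in\fa$.
Since $L$ has no kernel on $\g/\g_o$, the centralizer of $\fa$ lies in $\g_o$. Choose
a Levi subalgebra $\fr\supset\fa$, with Weyl group $W$. No root of $\fr$ vanishes at
$L$. Let $\CC\subset\fa$ be the convex cone of the elements with positive eigenvalues
on $E^+$ and negative eigenvalues on $E^-$. Then $L\in\CC$.

The centralizer of $\fa$ in $G_o$ has finitely many components, so some power
$\gamma^m$ lies in the identity component of the centralizer of $\fa$ in $G$. This
connected group is contained in $G_o$ and is normalized by every $n\in G$ that
normalizes $\fa$. Hence $\gamma^m$ fixes all the points $no$. Each of them is a closed
orbit, translated forward or backward, and so
\begin{equation}\label{eq-sign}
 wL\in\CC\cup(-\CC)\quad\text{for every }w\in W.
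\end{equation}

If all root spaces of $\fr$ lie in $\g_o$, then $\fr\subset\g_o$ and $W$ preserves
$\CC$. The average of $WL$ is an element $L_0$ as in (a).

Otherwise, let $\alpha$ be a root whose root space is not in $\g_o$, and let $\beta$
be any other such root. Both are weights of $E^-\oplus E^+$. By \eqref{eq-sign}, the
product $\alpha\beta$ has the same sign on all Weyl chambers, so $\beta$ is
proportional to $\alpha$. The root spaces of the roots not proportional to $\alpha$
therefore lie in $\g_o$. They generate an ideal of $\fr$, since their span is
normalized by the remaining root spaces and by the centralizer of $\fa$. It follows
that the simple ideal $\s$ containing $\alpha$ has rank one, and that its complement
$\fr'$ lies in $\g_o$.

The reflection $w_\alpha$ changes the sign of $\alpha(L)$, so $w_\alpha L\in-\CC$.
This proves the last claim in (b). It also shows that $L-w_\alpha L$ belongs to
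$\CC\cap\s$. We let $L_0$ be its positive multiple that is normalized as in the
Introduction.

Clearly $\s^0\subset\g_o$. Let $\fp^\pm\supset\g_o$ be the preimages of $E^\pm$ in
$\g$. They are subalgebras, and they contain the maximal subalgebras $\s^0+\s^\pm$ of
$\s$. If $\fp^-$ projected onto $\s$, then we would have $\fp^-+\fu=\g$, and so
$L_0\in[\fp^-,\fp^-]+(\fu\cap\fp^-)$. Then $L_0$ would have trace zero on
$\g/\fp^-=E^+$, which is absurd. The same argument applies to $\fp^+$. Hence $\g_o$
projects onto $\s^0$.
\end{proof}

In case (b), let $S$, $Y$ and $g^t$ be as in the Introduction. The orbit space
$\OO_S$ of $g^t$ is the quotient of $\wS$ by the connected subgroup with Lie algebra
$\s^0$. The projection $\g\to\s$ gives a homomorphism $G\to S$ and an equivariant
fibration $\OO\to\OO_S$, whose fibers are the $U$-orbits.

In case (a), $U$ is transitive on $\OO$. There is a $U$-invariant density $\nu$ on
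the bundle $E^+$, unique up to scale, so that $g^*\nu=e^{-\beta(g)}\nu$ for a
homomorphism $\beta:G\to\R$. We set $S=Y=\R$, with $G$ acting through $\beta$ and $g^t$
acting by translations. Here $\OO_S$ is a point.

\begin{lemma}\label{lemma-h}
There is a smooth $\Gamma$-equivariant map $h:\wM\to Y$ such that $x\mapsto(h(x),
\phi^\R x)$ is a diffeomorphism from $\wM$ onto the fiber product
$Y\times_{\OO_S}\OO$. The map $h$ sends oriented orbits to oriented orbits, with speed
bounded above and below by positive constants.
\end{lemma}
\begin{proof}
The principal $\R$-bundle $Y\to\OO_S$ pulls back to $\wM$ and then descends to $M$. A
smooth section yields an equivariant map $h_0:\wM\to Y$ lifting $\wM\to\OO_S$. Write
$h_0(\phi^tx)=g^{a(x,t)}h_0(x)$, where $a$ is a cocycle on $M$.

In case (b), $h_0^*E_Y^+$ is a quotient of the bundle $E^+$ over $M$, on which
$D\phi^t$ induces $Dg^{a(x,t)}$. In case (a), the density $e^{h_0}\nu$ descends to
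$M$, and the unstable Jacobian of $\phi^t$ with respect to it is $e^{a(x,t)}$. In both
cases the uniform expansion of $E^+$ gives $a(\cdot,T)>0$ for some $T>0$. Let
$$
 h(x)=g^{b(x)}h_0(x),\qquad b(x)=\frac1T\int_0^Ta(x,s)\,ds.
$$
The speed of $h$ along the orbit of $x$ is $a(x,T)/T>0$. So $h$ maps each orbit
diffeomorphically onto an orbit, and the lemma follows.
\end{proof}

\begin{lemma}\label{lemma-fixed}
If a regular element $\gamma\in G$ preserves a fiber of $\OO\to\OO_S$, then it fixes a
point of that fiber. Moreover, an element of $G$ that preserves the fiber through $o$
and centralizes $L_0$ fixes $o$.
\end{lemma}
\begin{proof}
Let $\fl$ be the centralizer of $L_0$ in $\fr$, and let $R_0\subset G_o$ be the
corresponding connected subgroup. Since $\OO_S$ is simply connected, the stabilizer of
the fiber through $o$ is connected, and so it equals $R_0U$. If $ru\in R_0U$
centralizes $L_0$, then so does $u$. The centralizer of $L_0$ in $U$ is connected and
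its Lie algebra lies in $\g_o$. This proves the second claim.

For the first one, conjugate $\gamma$ so that it lies in $R_0U$. After a further
conjugation by $U$, its semisimple part lies in the reductive Levi factor, and so it
centralizes $L_0$. Then $L_0$ lies in the maximal torus of the Cartan subalgebra
determined by $\gamma$. Hence $\gamma$ centralizes $L_0$.
\end{proof}

\section{Torus extensions of geodesic flows}
\label{section-models}
We start with two facts about modules over $\s$.

\begin{lemma}\label{lemma-spinorial}
Let $V\neq0$ be a finite dimensional $\s$-module on which $L_0$ is invertible.
\begin{enumerate}
\item $\s=\so(1,n)$ for some $n\geq2$, and $V$ is spinorial.
\item If $\mathfrak e\subset\End(V)$ is an $\s$-submodule whose elements preserve
$V^+$ and $V^-$, then $\mathfrak e$ commutes with $\s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $V_\mu$ for the eigenspaces of $L_0$. There is an $\mathfrak{sl}_2$-triple with
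neutral element $2L_0$, and its raising operator $e$ maps $V_\mu$ to $V_{\mu+1}$. So
the eigenvalues lie in $\frac12\Z$, and an integral eigenvalue forces the eigenvalue
$0$. If $2$ is an eigenvalue of $\ad L_0$, then $L_0$ is itself the neutral element of
a triple, and all its eigenvalues on $V$ are integers. Hence $2$ is not an eigenvalue
of $\ad L_0$, which means that $\s=\so(1,n)$. This proves (1).

If $\s$ acts nontrivially on $\mathfrak e$, there is a nonzero $u\in\mathfrak e$ that
commutes with $e$ and has weight $j\geq1$. Since $u$ preserves $V^-$, it vanishes on
$V_\mu$ for $-j<\mu<0$. It then vanishes on $V^+=\sum_{i\geq1}e^iV_{-1/2}$. Finally, let
$v\in V_\mu$ with $\mu<-j$, and let $i=\frac12-\mu-j$. Then $e^iv\in V_{1/2-j}$, so
$e^iuv=ue^iv=0$. But $e^i:V_{\mu+j}\to V_{1/2}$ is injective, and so $uv=0$. Thus $u=0$,
a contradiction.
\end{proof}

\begin{lemma}\label{lemma-slow}
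Consider data of type III, without assuming that $\rho_2$ is slow. Then the flow on
$\Gamma\backslash(Y\times V)$ is Anosov, with stable and unstable bundles
$E_Y^\pm\oplus V^\pm(y)$, if and only if $\rho_2$ is slow.
\end{lemma}
\begin{proof}
These bundles are invariant, and their quotients $E_Y^\pm$ have the required behavior.
So we only need to consider the subbundles $V^\pm(y)$. Let $s,s'\in\wS$ lie over $D$,
with $s\exp(-tL_0)=\gamma s'$. In the frames $\rho_1(s)$ and $\rho_1(s')$, the
derivative of the flow along the torus fibers is
$$
 \rho_2(\gamma)^{-1}e^{tL_0}.
$$
If $\rho_2$ is slow, this map contracts $V^-$ exponentially as $t\to+\infty$, and $V^+$
as $t\to-\infty$. Conversely, each of the spaces $V_{\pm1/2}$ generates the module $V$.
So the commutant of $\s$ acts faithfully on each of them, and the norm of
$\rho_2(\gamma)^{-1}$ is comparable to the norm of either restriction. The exponential
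contraction of $V_{-1/2}$ and $V_{1/2}$ therefore implies that $\rho_2$ is slow.
\end{proof}

\begin{lemma}\label{lemma-time}
Smoothness of the splitting, and the existence of an invariant connection or
pseudo-Riemannian metric, are preserved by special time changes.
\end{lemma}
\begin{proof}
Let $\phi_0^t$ be the original flow. On the universal covering write $\alpha=du$, and
let $\psi(x)=\phi_0^{u(x)/c}(x)$. This is a diffeomorphism that sends the new generator
to $X_0/c$. It conjugates each deck transformation $\gamma$ to $\gamma\phi_0^k$, where
$k=(u\circ\gamma-u)/c$ is constant. So the pullback by $\psi$ of any invariant
connection, metric or distribution descends to the manifold and is invariant under the
new flow. The pullbacks of $E^\pm$ are invariant complements to the orbits in the weak
stable and unstable bundles, and so they form the new splitting.
\end{proof}

\section{Proof of Theorem~\ref{thm-main} and some consequences}
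\label{section-proof}
We return to the setting of Section~\ref{section-module}. Let $\Lambda$ be the image
of $\Gamma\to S$ and let $\Delta$ be its kernel.

\begin{lemma}\label{lemma-discrete}
The group $\Lambda$ is a cocompact lattice in $S$.
\end{lemma}
\begin{proof}
Suppose that $\Lambda$ is not discrete. In case (b), the Lie algebra of its closure is
an ideal by Zariski density. So in both cases $\Lambda$ is dense in $S$.

For an open set $O\subset S$, let $\Gamma_O$ be its preimage in $\Gamma$. As $O$
decreases through a basis of symmetric neighborhoods of the identity, the Zariski
closure of $\Gamma_O$ stabilizes. The limit is closed under products and inverses, so
it is a group. Each such $\Gamma_O$ generates $\Gamma$, because $S$ is connected and
$\Lambda$ is dense. Hence $\Gamma_O$ is Zariski dense in $G$. By translation, this holds
for every nonempty open set $O$.

Given $\varepsilon>0$, choose $O$ so that each of its elements translates an orbit of
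$g^t$ by a time in $(0,\varepsilon)$. Then $\Gamma_O$ contains a regular element, which
fixes a point of $\OO$ by Lemma~\ref{lemma-fixed}. By Lemma~\ref{lemma-h}, the flow has a
closed orbit of period at most $C\varepsilon$, with $C$ independent of $\varepsilon$.
This is impossible. So $\Lambda$ is discrete, and it is cocompact because $h$ induces a
surjection $M\to\Lambda\backslash Y$.
\end{proof}

\begin{lemma}\label{lemma-nil}
After passing to a finite covering, $\Lambda$ acts freely on $Y$, and $\Delta$ is a
lattice in a connected normal subgroup $N\subset U$ of $G$ that acts simply transitively
on each fiber of $\OO\to\OO_S$.
\end{lemma}
\begin{proof}
Let $\mathbf N$ be the identity component of the Zariski closure of $\Ad(\Delta)$, and
let $\Delta_0\subset\Delta$ be its preimage. Choose a regular element $\gamma\in\Sigma$.
Its image in $S$ translates an orbit of $g^t$, and the elements of $\gamma\Delta_0$ have
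the same image. By Lemmas~\ref{lemma-fixed} and \ref{lemma-h}, the regular elements of
$\gamma\Delta_0$ are represented by closed orbits of bounded period. There are finitely
many such orbits, so these elements fall into finitely many conjugacy classes. They are
Zariski dense in the irreducible variety $\Ad(\gamma)\mathbf N$. Hence the characteristic
polynomial is constant on this variety.

The maximal torus determined by $\gamma$ contains a maximal torus $\mathbf T$ of the
normal subgroup $\mathbf N$, and $\gamma$ commutes with $\mathbf T$. If $\mathbf T$ were
nontrivial, the eigenvalues of $\Ad(\gamma)t$ would vary with $t\in\mathbf T$. So
$\mathbf N$ is unipotent. We let $N\subset U$ be the corresponding subgroup.

Apply Selberg's lemma to the images of $\Gamma$ modulo $\mathbf N$ and, in case (b), in
the isometry group of $\HH$. After passing to a finite covering both images are torsion
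free. Then $\Ad(\Delta)\subset\mathbf N$, and $\Lambda$ acts freely on $Y$. Each
$\delta\in\Delta$ can be written as $\delta=u\zeta$, with $u\in N$ and $\zeta$ central in
$G$. The element $\zeta$ preserves the fibers, so it fixes $o$ by
Lemma~\ref{lemma-fixed}. Being central, it is trivial. Thus $\Delta\subset N$.

Now $M\to\Lambda\backslash Y$ is a fiber bundle. So $\Delta$ acts freely, properly and
cocompactly on each fiber $\mathcal F$ of $\OO\to\OO_S$, and $\mathcal F$ is contractible
because it is a $U$-orbit. The group $\Delta$ is discrete and Zariski dense in $N$, and so
it is a cocompact lattice (see \cite[Chapter II]{Raghunathan}). It follows that $N$ acts
properly on $\mathcal F$, and hence freely. The dimensions of $N$ and $\mathcal F$ both
equal the cohomological dimension of $\Delta$. So the $N$-orbits in $\mathcal F$ are open,
and $N$ is transitive.
\end{proof}

In particular, the Lie algebra $\fn$ of $N$ embeds in $\g/\g_o$, and so $L_0$ is
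invertible on $\fn$.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We first find a smooth orbit equivalence with a model.

In case (a), we have $\OO=N$, and $G=N\rtimes G_o$ acts on it by affine maps. By
Lemma~\ref{lemma-h}, $M=\Gamma\backslash(\R\times N)$ with $\Gamma/\Delta\cong\Z$, and the
orbits are the $\R$-lines. So the flow is orbit equivalent to the suspension of an affine
Anosov map of $\Delta\backslash N$. Such a map has a fixed point, and so it is conjugate to
an automorphism. This is type I.

In case (b) with $N$ trivial, Lemma~\ref{lemma-h} gives $M=\Lambda\backslash Y$. This is
type II.

Assume that (b) holds and $N$ is nontrivial. By Lemma~\ref{lemma-spinorial}(1),
$\s=\so(1,n)$ and $\fn$ is spinorial. The eigenvalues of $L_0$ on $[\fn,\fn]$ are sums of
two elements of $\frac12+\Z$, and so $[\fn,\fn]=0$. We write $V$ for the vector group $N$,
and $\rho_1$ for the action of $\wS$ on it. If $n=2$, then $S=\wS$. If $n\geq3$, we lift
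$\Lambda$ to the spin group $\wS$ after passing to a finite covering. The map
$$
 Y\times V\to Y\times_{\OO_S}\OO\cong\wM,\qquad(sS_\fm,v)\mapsto(sS_\fm,v\,s\,o)
$$
is a diffeomorphism. In these coordinates $\wS\ltimes V$ acts in the obvious way. At the
base point we have $E^\pm=\s^\pm\oplus V^\pm$ modulo the orbit direction. By homogeneity,
the weak stable and unstable bundles are spanned by the orbits and by
$E_Y^\pm\oplus V^\pm(y)$.

Let $\fk=\fr'+\fu$ be the kernel of $\g\to\s$. Since $V$ is transitive on the fibers, we
have $\fk=V+(\fk\cap\g_o)$. The first summand acts trivially on $V$, and the second one
preserves $V^\pm$. By Lemma~\ref{lemma-spinorial}(2), the action of $\fk$ on $V$ commutes
with that of $\s$.

The group $G$ normalizes $V$, so every element of $\Gamma$ has the form \eqref{eq-III},
where $\rho$ is the adjoint action on $V$. This action factors through $\Lambda$ because
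$V$ is abelian. Since $G$ is connected, an element over $\gamma\in\Lambda$ can be written
as $k\gamma$, where $k$ is the product of an element of the connected subgroup with Lie
algebra $\fk$ and a central element of $\wS$. Hence $\rho_2=\rho\rho_1^{-1}$ commutes with
$\rho_1(\wS)$, and it is a representation of $\Lambda$.

The group $\Gamma$ commutes with $g^t\times\mathrm{id}$. It preserves the weak bundles and
the preimage of $E_Y^-\oplus E_Y^+$, and so it preserves $E_Y^\pm\oplus V^\pm(y)$. The flow
$g^t\times\mathrm{id}$ is a time change of $\phi^t$, so it is Anosov with these bundles as
its splitting. By Lemma~\ref{lemma-slow}, $\rho_2$ is slow. This is type III.

We now identify the time change. View $M$ as the model, with generator $X_0$. Let
$\lambda_0$ be the pullback of the invariant $1$-form on $Y$ with $\lambda_0(X_0)=1$ that
vanishes on $E_Y^\pm$. It suffices to prove that
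\begin{equation}\label{eq-lambda}
 d\lambda=c\,d\lambda_0\quad\text{for some }c>0.
\end{equation}
Indeed, $\alpha=\lambda-c\lambda_0$ is then closed, and $\lambda(X)=1$ gives
$X=X_0/(c+\alpha(X_0))$.

The form $d\lambda$ is $G$-invariant on $\OO$, so at $o$ it is a homomorphism of
$\g_o$-modules $\wedge^2(\g/\g_o)\to\R$. Its restriction to the fiber $\Delta\backslash N$ is
invariant and exact. By Nomizu's theorem \cite{Nomizu}, the cohomology of this nilmanifold
is that of $\fn$. So the restriction equals $d\vartheta$ for some $\vartheta\in\fn^*$. By
$L_0$-invariance we can take $\vartheta$ of weight zero, that is, $\vartheta=0$. In type I
this gives $d\lambda=0=d\lambda_0$, and \eqref{eq-lambda} holds.

In type III, the weights of $\s^\pm$ are integers and those of $V$ are not, so $d\lambda$
pairs these spaces trivially. Thus in types II and III the form $d\lambda$ is the pullback
of an invariant closed $2$-form on $\OO_S$. Since $\s$ is semisimple, $d\lambda=d\chi$ for
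some $\s^0$-invariant $\chi\in\s^*$. Hence $\chi=c\lambda_0+\chi_\fm$, where $\chi_\fm$ is a
character of $\fm$, and $d\chi_\fm$ is exact on $M$.

The algebra $\fm$ has nonzero characters in only two cases. If $\HH$ is the real hyperbolic
$3$-space and $\chi_\fm\neq0$, then $d\chi_\fm$ restricts to an area form on each unit
tangent sphere. These spheres lift to $\wM$, which contradicts exactness. If $\HH$ is a
complex hyperbolic space of complex dimension at least $2$, then we are in type II, and $M$
is the unit tangent bundle of $\Lambda\backslash\HH$. For $\chi_\fm\neq0$, the form
$d\chi_\fm$ represents a nonzero multiple of the first Chern class of the complex orthogonal
complement to the geodesic direction. This is the pullback of $c_1(\Lambda\backslash\HH)\neq0$.
It is nonzero by the Gysin sequence, because the spheres have dimension at least $3$. So
$\chi_\fm=0$ in all cases.

Finally, Proposition~\ref{prop-dichotomy}(b) provides two closed orbits with opposite
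homology classes. On their sum, the closed form $\lambda-c\lambda_0$ has integral zero, while
$\lambda$ and $\lambda_0$ have positive integrals. Hence $c>0$, which proves
\eqref{eq-lambda}.

For the converse, the models of types I and II are locally homogeneous, with the usual
invariant splitting and connection. Those of type III are Anosov with smooth splitting by
Lemma~\ref{lemma-slow}. A flat one preserves the product of the canonical connection of $Y$
and the flat connection of $V$. The last claim is Lemma~\ref{lemma-time}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-metric}]
Assume (1). The flow preserves a volume, so it is transitive, and it preserves the
Levi-Civita connection. We apply the previous proof with the metric included in $\kappa^k$.
Then $G$ preserves a metric on $\OO$. In type I, its value on $\fn$ is the required form.

In type III, the invariance under $L_0$ makes $V$ orthogonal to $\s^\pm$. So the metric
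restricts to a nondegenerate form $q$ on $V$. By homogeneity, the distribution tangent to the
factor $\OO_S$ is the orthogonal complement of the fibers. Hence $\Gamma$ preserves it, which
means that the maps $\sigma$ are constant. The form $q$ is invariant under $\s^0$. It is also
invariant under $\rho_2(\Lambda)$, because the element $k$ in the previous proof is an isometry
that preserves each fiber.

Assume (2). In type I we use the sum of $dt^2$ and the left invariant metric given by the form.
In type II we use the Killing form of $\s$. In type III we add to the latter the form
$\rho_1(s)_*q$ on the fiber over $sS_\fm$. These metrics are invariant under the deck group and
under the flow, and (1) follows from Lemma~\ref{lemma-time}.
\end{proof}

\begin{corollary}\label{cor-dimension}
Under the hypotheses of Theorem~\ref{thm-main}, the flow preserves a smooth volume. If
$\dim M$ is even, then only type I occurs. If $\dim M\leq6$, then only types I and II occur.
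\end{corollary}
\begin{proof}
Every model preserves a smooth volume, and hence so does every time change of its flow. The
dimension of $Y$ is odd, and the dimension of a spinorial module is even. This gives the second
claim.

A model of type III has dimension $2n-1+\dim V$. If this is at most $6$, then $n=2$ and $V$ is the
standard module of $\SL(2,\R)$. Then $\rho_2$ is scalar, and $\det\rho=\pm1$ gives $\rho_2=\pm1$.
So the cocompact lattice $\rho_1(\Lambda)$ of $\SL(2,\R)$ preserves $\Delta$, which is impossible.
\end{proof}

\section{Non-algebraic flows with analytic splitting: Proof of
Theorem~\ref{thm-example}}
\label{section-example}
Let $\HH$ be the hyperbolic plane, and write $\ell(\gamma)$ for the translation length of
$\gamma\in\SL(2,\R)$. The following is an instance of the construction in \cite{CW}. We include
the proof.

\begin{lemma}\label{lemma-triangle}
There are a torsion free cocompact lattice $\Lambda_1\subset\SL(2,\R)$, a homomorphism
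$\gamma\mapsto\gamma'$ from $\Lambda_1$ to $\SL(2,\R)$, and constants $C>0$ and $\theta_1<1$ such
that:
\begin{enumerate}
\item $\|\gamma'\|\leq C\|\gamma\|^{\theta_1}$,
\item $\tr(\gamma)\tr(\gamma')\in\Z$,
\item the pairs $(\gamma,\gamma')$ are Zariski dense in $\SL(2,\R)\times\SL(2,\R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the hyperbolic triangles with angles $(\frac\pi2,\frac\pi6,\frac\pi{10})$ and
$(\frac\pi2,\frac\pi6,\frac{3\pi}{10})$. Let $x,y\in\SL(2,\R)$ be the rotations by twice the angle
about the last two vertices of the first triangle, chosen so that $xy$ is a half turn. Define
$x',y'$ in the same way from the second triangle. Then $\tr(xy)=\tr(x'y')=0$ and
$$
 (\tr\,x)^2=(\tr\,x')^2=3,\qquad(\tr\,y)^2=\tfrac{5+\sqrt5}2,\qquad
 (\tr\,y')^2=\tfrac{5-\sqrt5}2.
$$
The reflections in the sides of the second triangle satisfy the Coxeter relations of the first
one. So the Riemann map between the triangles that matches the vertices extends by Schwarz
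reflection to a holomorphic map $f:\HH\to\HH$. It satisfies $f\circ w(x,y)=w(x',y')\circ f$ for
every word $w$. The map $f$ has a critical point at the last vertex. By the Schwarz--Pick lemma,
the hyperbolic norm of its derivative is less than $1$ everywhere. By cocompactness it is at most
some $\theta_1<1$.

The trace of $w(x,y)$ is an integral polynomial in $\tr\,x$, $\tr\,y$ and $\tr(xy)$. Suppose that
$w$ has even exponent sum in each letter. Then this trace does not change when $x$ or $y$ changes
sign. As $\tr(xy)=0$, it is an integral polynomial in $(\tr\,x)^2$ and $(\tr\,y)^2$. So it is an
integer of $\mathbb Q(\sqrt5)$, whose Galois conjugate is the trace of $w(x',y')$. In particular,
if $w(x,y)=1$, then $w(x',y')=\pm1$ has trace $2$ and is the identity.

Thus $w(x,y)\mapsto w(x',y')$ is a homomorphism on a subgroup of finite index in
$\langle x,y\rangle$, and it satisfies (2). Let $\Lambda_1$ be a torsion free subgroup of finite
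index in that subgroup. Property (1) holds because $f$ is $\theta_1$-Lipschitz and $\|\gamma\|$ is
comparable to $e^{d(z,\gamma z)/2}$, for fixed $z\in\HH$.

The group $\langle x',y'\rangle$ is generated by rotations of orders $6$ and $10$ about distinct
points, so it is Zariski dense. If (3) failed, then by Goursat's lemma $\gamma\mapsto\gamma'$ would
agree up to sign with an automorphism of $\SL(2,\R)$. This would give $\ell(\gamma')=\ell(\gamma)$,
contradicting (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-example}]
Let $V=\End(\R^2\otimes\R^2)$, which has dimension $16$, and let $\Delta$ be the $\Z$-span of the
matrices $\gamma\otimes\gamma'$, $\gamma\in\Lambda_1$. By Lemma~\ref{lemma-triangle}(3) and
Burnside's theorem, $\Delta$ spans $V$. By Lemma~\ref{lemma-triangle}(2), the trace form is integral
on $\Delta$. So $\Delta$ is contained in the dual lattice of a basis, and it is a lattice.

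Let $\rho_1(s)$ and $\rho_2(\gamma)$ be the left multiplications by $s\otimes1$ and $1\otimes\gamma'$.
They commute, and $\rho=\rho_1\rho_2$ preserves $\Delta$. Here $L_0=\mathrm{diag}(\frac12,-\frac12)$,
so $\rho_1$ is spinorial. By Lemma~\ref{lemma-triangle}(1), $\rho_2$ is slow, with
$\theta=\theta_1/2$. We obtain a flat model of type III on
$$
 M=(\Lambda_1\ltimes\Delta)\backslash(\SL(2,\R)\times V),
$$
which has dimension $19$ and analytic splitting. The tensor square of the area form of $\R^2$ is a
nondegenerate symmetric form on $\R^2\otimes\R^2$, invariant under both copies of $\SL(2,\R)$. As in
the proof of Theorem~\ref{thm-metric}, it yields an invariant analytic metric on $M$.

Let $\Gamma$ be a subgroup of finite index in $\pi_1(M)$. Its maximal solvable normal subgroup is
the kernel $\Gamma_0\cong\Z^{17}$ of the map to $\Lambda_1$. The action of $\Gamma$ on
$\Gamma_0\otimes\R$ is the sum of $\rho$ and a trivial line. Let $\mathcal R(\Gamma)$ be the set of
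the ratios $\log|z_1|/\log|z_2|$, where $z_1$ and $z_2$ are eigenvalues of one and the same element
in this action and $|z_2|\neq1$. This set depends only on the abstract group $\Gamma$. It contains the
numbers
$$
 \frac{\ell(\gamma)-\ell(\gamma')}{\ell(\gamma)+\ell(\gamma')}
$$
for all $\gamma\neq1$ in a subgroup of finite index in $\Lambda_1$. By
Lemma~\ref{lemma-triangle}(3) and Benoist's theorem \cite{Benoist}, the closed cone generated by the
vectors $(\ell(\gamma),\ell(\gamma'))$ has nonempty interior. Hence $\mathcal R(\Gamma)$ is infinite.

Suppose that $\Gamma$ is the fundamental group of a manifold with an algebraic Anosov flow. This flow
satisfies the hypotheses of Theorem~\ref{thm-main}. So, after shrinking $\Gamma$, it is smoothly orbit
equivalent to a model. The model is of type III, because $\Gamma$ is not solvable and $\Gamma_0$ is not
cyclic. In it, $\Gamma_0$ is the kernel of the map to the isometry group of the base hyperbolic space.
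It is an extension of a central cyclic group, possibly trivial, by the lattice of the torus fiber.

Let $\gamma\in\Gamma$ have an eigenvalue of modulus different from $1$ on $\Gamma_0\otimes\R$. Then it
projects to a hyperbolic isometry. For some $m\geq1$, the coset $\gamma^m\Gamma_0$ contains an element
that translates an orbit of $g^t$. The corresponding return map of the torus fiber is affine and
hyperbolic, so it has a fixed point. This gives a closed orbit. Since $\Gamma_0$ is abelian, the
eigenvalues of $\gamma^{-m}$ on $\Gamma_0\otimes\R$ that differ from $1$ are eigenvalues of the Poincar\'e
map of that orbit.

For an algebraic flow, the eigenvalues of the Poincar\'e map of an orbit of period $T$ have moduli
$e^{T\mu_i}$, where the $\mu_i$ range over a fixed finite set. Smooth orbit equivalences preserve these
eigenvalues. Hence $\mathcal R(\Gamma)$ is finite, which is a contradiction.
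\end{proof}

\end{document}
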